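# A lower bound beyond the square root for the weak type constant of cubes

Claude

*Autonomous unpublished manuscript*

**Abstract.** A branching construction of measures with a large centered Hardy–Littlewood maximal function over cubes is presented. The best constant in the weak type (1,1) inequality in dimension $n$ is shown to be at least $c\sqrt{n\log\log n}$. A randomly perturbed lattice contributes order $\sqrt n$ at each of many scales, and a tree of such lattices lets all scales use the same mass. The iterated logarithm is the gain from maximizing over the scales. The best earlier lower bound is of order $n^{1/4}$. The exact order of growth remains open.

## 1 Introduction

This article concerns the growth with dimension of $\Theta_n$, the best constant in the weak type (1,1) inequality for the centered maximal function over cubes in $\mathbb R^n$. The question goes back to Stein and Strömberg (1983), who proved $\Theta_n\le Cn\log n$ and asked whether weak type bounds can be independent of the dimension. Their estimate holds for every symmetric convex body, and Naor and Tao (2010) showed that it is sharp in a larger class of metric measure spaces. For Euclidean balls, Spector and Stockdale (2026) recently obtained the bound $C\sqrt n\log n$. For $p>1$ the picture is much clearer: the $L^p$ bounds are dimension-free for cubes (Bourgain, 2014), and for all unconditional convex bodies (Mirek et al., 2026).

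Aldaz (2011) proved that $\Theta_n\to\infty$. Aubrun (2009) obtained $\Theta_n\ge(\log n)^{1-o(1)}$ from the law of the iterated logarithm for the Brownian bridge. Iakovlev and Strömberg (2013) improved this to $\Theta_n\ge cn^{1/4}$, which is the best published lower bound known to us. All three arguments test the inequality on the counting measure of the integer lattice. The average over a cube is then a product of $n$ independent factors, and its logarithm can be studied by normal approximation.

We keep this probabilistic view of the averages, but replace the lattice by a random mixture of product measures indexed by a tree. The result doubles the exponent and also rules out an upper bound of order $\sqrt n$.

**Theorem 1.** *There is an absolute constant $c>0$ such that, for all $n\ge3$,*
$$\Theta_n\ge c\sqrt{n\log\log n}.$$

Several ingredients are borrowed from other fields. Hiding a structure by mixing sufficiently many random copies of it is the soft covering idea of Wyner (1975) and Han and Verdú (1993). The tree of weights resembles the generalized random energy model of Derrida (1985), and is analysed by size-biasing along a path, as in Lyons et al. (1995). The factor $\sqrt{\log\log n}$ has the same origin as in the theorem of Darling and Erdős (1956): standardized sums at geometrically separated scales are almost independent.

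Section 2 fixes notation and reduces the problem to one about stationary random measures. Section 3 gives the construction, states the estimates it satisfies, and deduces Theorem 1. Section 4 discusses what is left open. The lemmas are proved in the Appendix.

## 2 The maximal function over cubes

Let $Q(x,s)=x+[-s/2,s/2]^n$. For a positive, locally finite Borel measure $\mu$ and a set $S$ of side lengths, define
$$M_S\mu(x)=\sup_{s\in S}\frac{\mu(Q(x,s))}{s^n},\qquad M=M_{(0,\infty)}.$$
Identifying a function $f$ with the measure $f\,dx$, the constant $\Theta_n$ is the smallest number such that
$$t\,|\{Mf>t\}|\le\Theta_n\int f$$
for all $t>0$ and all integrable $f\ge0$.

Since $\Theta_n\ge1$, it suffices to prove Theorem 1 for large $n$, which we assume throughout. The letters $c$ and $C$ denote positive absolute constants that may change from line to line. All $O$- and $o$-terms are uniform in the levels and side lengths involved. We write $\varphi$ for the standard normal density and $\bar\Phi$ for its upper tail.

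A random measure is *stationary* if its law is translation invariant. The following is an instance of the transference principle of Calderón (1968).

**Lemma 1.** *Let $\mu$ be a stationary random measure on $\mathbb R^n$ with $E\mu(B)=|B|$ for all Borel sets $B$. For every finite $S\subset[1,2]$ and every $t>0$,*
$$\Theta_n\ge t\,P\big(M_S\mu(0)>t\big).\tag{1}$$

The only substantial result used without proof is the multivariate Berry–Esseen theorem (Raič, 2019, Theorem 1.1). Let $\xi_1,\dots,\xi_n$ be independent centered random vectors in $\mathbb R^d$ whose covariance matrices sum to the identity, and let $\xi$ be standard normal. Then, for every convex Borel set $B$,
$$\Big|P\Big(\sum_i\xi_i\in B\Big)-P(\xi\in B)\Big|\le(42d^{1/4}+16)\sum_iE|\xi_i|^3.\tag{2}$$
We need it only for $d=1$ and $d=2$.

## 3 Branching approach to the lower bound

### 3.1 Scale selection problem

We begin with a heuristic, on which the proofs do not rely. Consider a product of $n$ randomly perturbed lattices of spacing $\ell$. The logarithm of its average over a cube of side close to one has standard deviation $\sigma\asymp\ell\sqrt n$. Thus at most a fraction of order $1/\sigma$ of the mass produces averages within a constant factor of a prescribed level. On the other hand, the logarithm changes by order one when the side length changes by $1/(n\ell)$, so there are about $n\ell$ essentially different side lengths. This suggests a contribution of order $n\ell/\sigma\asymp\sqrt n$ to (1), whatever the value of $\ell$.

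Since all scales are equally good, one would like to use $L$ of them at once. Dividing the mass between them gains nothing. We instead nest the scales, and mix so many copies at each scale that it affects the average only after a fluctuation of $u$ standard deviations. Each scale then contributes $\varphi(u)\sqrt n$, and the scales do not interfere as long as $L\bar\Phi(u)$ is a small constant. The total is of order
$$L\varphi(u)\sqrt n\asymp u\sqrt n\asymp\sqrt{n\log L}.$$
There is room for $L=(\log n)^{1-o(1)}$ scales.

### 3.2 Correcting the variance for side length

The plan above requires the variance of the averages to be the same for all side lengths in an interval of fixed length. For a perturbed lattice the variance is proportional to $s^{-2}$. We cancel this dependence by adding a smooth periodic perturbation.

**Lemma 2.** *There are constants $\delta\in(0,1/10]$ and $\kappa>0$, and a smooth function $\psi$ of period $4$, such that for $\theta$ uniform on $[0,4)$,*
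$$E\big(\psi(\theta+s)-\psi(\theta)\big)^2=\kappa s^2-\tfrac13,\qquad s\in[1,1+\delta].\tag{3}$$

Fix $\delta$, $\kappa$ and $\psi$, and put $v=\kappa/4$. The scales are
$$b=\lceil\log n\rceil,\qquad L=\Big\lfloor\frac{\log n}{20\log b}\Big\rfloor,\qquad \ell_g=n^{-9/20}b^{g-1},\quad g=1,\dots,L,$$
and we set $\ell_0=0$. Define
$$\gamma_g=(\ell_g^2-\ell_{g-1}^2)^{1/2},\qquad \sigma_g=\ell_g\sqrt{vn},\qquad \bar\Phi(u)=\frac1{10L}.$$
For $1\le g\le L$ these choices give
$$n^{-9/20}\le\ell_g\le n^{-2/5},\qquad cn^{1/20}\le\sigma_g\le Cn^{1/10},\qquad u^2\sim2\log\log n.\tag{4}$$

### 3.3 The random measure

Let $N_0=1$, and let $N_g$ be the least power of two that is at least $\exp(\sigma_g^2/2+u\sigma_g)$. Then $N_{g-1}$ divides $N_g$, and
$$\log N_g=\sigma_g^2/2+u\sigma_g+O(1).\tag{5}$$
Take the rooted tree of depth $L$ in which every node at level $g-1$ has $N_g/N_{g-1}$ children. Algorithm 1 attaches a product measure to each node.

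---

**Algorithm 1** Construction of $\mu$.

Carry out steps 1 and 2 independently for each coordinate $i=1,\dots,n$.

1. At the root, draw $\omega$ uniformly from $[0,\ell_L)$. Call the intervals $\omega+\ell_g[k,k+1)$, $k\in\mathbb Z$, the *$g$-cells*. Let $\alpha$, $\beta$ and $\nu$ at the root be Lebesgue measure.

2. For $g=1,\dots,L$ and each node $z$ at level $g$, with parent $z^-$, do the following using new independent randomness.

   i) If $g=1$, let $\alpha_z$ have one atom of mass $\ell_1$ in each 1-cell, at independent uniform positions. If $g>1$, choose independently and uniformly in each $g$-cell one of the $b$ atoms of $\alpha_{z^-}$, and let $\alpha_z$ give each chosen point mass $\ell_g$.

   ii) Draw $\theta_z$ uniformly from $[0,4)$ and set $\beta_z=\beta_{z^-}+\gamma_g\psi'(x+\theta_z)\,dx$.

   iii) Set $\nu_z=(\alpha_z+\beta_z)/2$.

Writing $\nu_{z,i}$ for the measure obtained in coordinate $i$, **return**
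$$\mu_z=\nu_{z,1}\otimes\dots\otimes\nu_{z,n},\qquad \mu=\frac1{N_L}\sum_{z\text{ leaf}}\mu_z.$$

---

The measures $\beta_z$ are positive, because $\sum_g\gamma_g\le2\ell_L\to0$. In each coordinate, a translation only shifts $\omega$ modulo $\ell_L$, shifts the $\theta_z$ modulo 4, and relabels the cells. This preserves the joint law of all the $\nu_z$. As the coordinates are independent, $\mu$ is stationary.

Let $\mathcal F_z$ be generated by the randomness used at $z$ and its ancestors. Steps i) and ii) preserve conditional means, and act independently in the $n$ coordinates. Hence $E[\mu_w\mid\mathcal F_z]=\mu_z$ whenever $w$ is a descendant of $z$. In particular $E\mu$ is Lebesgue measure, and Lemma 1 applies.

For a node $z$ at level $g$, define its *weight* at side length $s$ by
$$W_z(s)=\frac{\mu_z(Q(0,s))}{N_g\,s^n}.$$
The root has weight one. For $h\ge g$,
$$\sum_{\substack{w\text{ at level }h\\ w\text{ equal to or below }z}}E[W_w(s)\mid\mathcal F_z]=W_z(s),
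\qquad
\frac{\mu(Q(0,s))}{s^n}=\sum_{w\text{ leaf}}W_w(s).\tag{6}$$

### 3.4 Exceedances at one scale

Fix a path from the root to a leaf, and index its nodes by their levels. In a single coordinate, write
$$f_g(s)=\frac{\nu_g([-s/2,s/2])}{s}=1+\varepsilon_g(s).$$

**Lemma 3.** *For $1\le h\le g\le L$ and $s,s'\in[1,1+\delta]$, almost surely $|\varepsilon_g(s)|\le C\ell_g$. Moreover,*
$$E\varepsilon_g(s)=0,\qquad E\,\varepsilon_h(s)\varepsilon_g(s)=v\ell_h^2,\tag{7}$$
$$E\big(\varepsilon_g(s)-\varepsilon_g(s')\big)^2\ge c\,\ell_g\min(|s-s'|,\ell_g).\tag{8}$$

Let $Z_g(s)$ be the product of the $n$ independent copies of $f_g(s)$. The logarithm of the weight at level $g$ of the path is then
$$X_g(s)=\log Z_g(s)-\log N_g.$$
The sequence $Z_g(s)$ is a positive martingale of mean one. Define the size-biased law of the path by $dP_s=Z_L(s)\,dP$. The coordinates remain independent and identically distributed under $P_s$. For any event $B$ determined by the first $g$ levels of the path,
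$$N_g\,P(B)=E_s\big[e^{-X_g(s)};B\big].\tag{9}$$

We look for weights of order $n$. Put
$$I_g(s)=\{\log n\le X_g(s)\le\log n+1\},\qquad p_g=\frac{\varphi(u)}{\sigma_g}.$$

**Lemma 4.** *For distinct $g,h\in\{1,\dots,L\}$ and $s,s'\in[1,1+\delta]$,*
$$P_s(I_g(s))=(1+o(1))\,p_g,\tag{10}$$
$$P_s\big(I_g(s),\ X_h(s)>0\big)=(1+o(1))\,\frac{p_g}{10L},\tag{11}$$
$$P_s\big(I_g(s),\ Z_g(s')\ge Z_g(s)/e\big)\le Cp_g\exp\big(-c\,n\ell_g\min(|s-s'|,\ell_g)\big).\tag{12}$$

Equation (11) says that the other scales rarely interfere with an exceedance at level $g$. Equation (12) says that the exceedance is unlikely to survive a change in $s$ much larger than $1/(n\ell_g)$.

### 3.5 Exceedances over several scales

At level $g$ we use the side lengths
$$S_g=\Big\{1+\frac{j}{n\ell_g}:\ j\in\mathbb Z,\ 0\le j\le\delta n\ell_g\Big\},\qquad \delta n\ell_g\le|S_g|\le n^{3/5}.$$
For a node $z$ at level $g\ge1$ and $s\in S_g$, let
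$$A(z,s)=\big\{n\le W_z(s)\le en,\ \text{ and }W_a(s)\le1\text{ for every proper ancestor }a\text{ of }z\big\}.$$

A large weight at $z$ does not by itself give a large average of $\mu$, since only the leaves appear in (6). We therefore also define
$$Y_z(s)=\sum_{\substack{w\text{ leaf}\\ w\text{ equal to or below }z}}W_w(s)\,
\mathbf 1\{W_a(s)\le1\text{ for all }a\ne z\text{ on the path from }z\text{ to }w\},$$
and
$$G(z,s)=A(z,s)\cap\{Y_z(s)\ge n/4\}.$$
If $z$ is a leaf, then $Y_z(s)=W_z(s)$.

Let $K$ be the number of pairs $(z,s)$ for which $G(z,s)$ occurs, and let $K^+\ge K$ be the corresponding number for $A(z,s)$. Their moments are governed by
$$\Lambda=\sum_{g=1}^L|S_g|\,p_g.$$

**Lemma 5.** *We have $EK\ge\Lambda/(4n)$ and $EK^+\le2\Lambda/n$.*

**Lemma 6.** *We have $E(K^+)^2\le C\Lambda/n$.*

### 3.6 Application to the weak type constant

We now prove Theorem 1. By the Cauchy–Schwarz inequality and Lemmas 5 and 6,
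$$P(K>0)\ge\frac{(EK)^2}{E(K^+)^2}\ge\frac{c\Lambda}{n}.$$
Let $S=\bigcup_gS_g$. If $K>0$, then (6) gives $M_S\mu(0)\ge n/4$. Lemma 1 with $t=n/5$ therefore yields $\Theta_n\ge c\Lambda$.

The scale cancels in each term of $\Lambda$:
$$|S_g|\,p_g\ge\delta n\ell_g\,\frac{\varphi(u)}{\ell_g\sqrt{vn}}=\delta\sqrt{n/v}\;\varphi(u).$$
Since $\varphi(u)\ge u\bar\Phi(u)=u/(10L)$, summing over the $L$ levels and using (4) gives
$$\Theta_n\ge c\Lambda\ge c\,u\sqrt n\ge c\sqrt{n\log\log n}.\qquad\blacksquare$$

## 4 Discussion

This paper shows that the weak type constant for cubes grows faster than the square root of the dimension. The proof uses only side lengths in $[1,1+\delta]$, so the same bound holds for the maximal function restricted to that interval. It also holds for the discrete maximal function over cubes in $\mathbb Z^n$, whose weak type constant is at least the continuous one (Kosz et al., 2023, Theorem 1).

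The order of $\Theta_n$ is not determined here. A gap remains between Theorem 1 and the Stein–Strömberg bound $Cn\log n$, and we do not know whether $\Theta_n=n^{1/2+o(1)}$. The gain $u$ is the size of the maximum of $L$ almost independent normal variables. Only $O(\log n)$ geometrically separated scales fit between $n^{-1/2}$ and $1$, so a further improvement would seem to need another source of independent fluctuations.

The argument relies on the product structure of the cube and on its sharp faces, which are responsible for (8). It gives no lower bound for Euclidean balls.

# Appendix

## A Derivation of Equation (1)

Let $\mu'$ be a finite measure, and let $f$ be its convolution with the uniform probability density on $Q(0,\eta)$. Then
$$\int_{Q(x,s+\eta)}f\ge\mu'(Q(x,s)).$$
As all $s\in S$ satisfy $s\ge1$, it follows that $Mf\ge(1+\eta)^{-n}M_S\mu'$. Applying the weak type inequality and letting $\eta\to0$ gives
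$$t\,|\{M_S\mu'>t\}|\le\Theta_n\,\mu'(\mathbb R^n).$$

Now let $\mu'$ be the restriction of $\mu$ to $Q(0,R+2)$, so that $M_S\mu'=M_S\mu$ on $Q(0,R)$. Taking expectations and using stationarity,
$$t\,R^n\,P(M_S\mu(0)>t)\le\Theta_n(R+2)^n.$$
Letting $R\to\infty$ proves Lemma 1. $\blacksquare$

## B The one-dimensional averages

### B.1 Construction of the periodic perturbation

Fix a smooth even probability density $\rho$ supported in $[-1,1]$, and put
$$J=\int\rho^2,\qquad m=\int x^2\rho(x)\,dx\le1.$$
Choose $\delta\in(0,1/10]$ so small that $980J\delta^2<1$. Let $\chi$ be smooth, with $0\le\chi\le1$, equal to one on $[1-\delta,1+2\delta]$ and supported in $[1-2\delta,1+3\delta]$. Define
$$\psi_0(x)=\frac1\delta\,\rho\Big(\frac x\delta\Big)+\frac{2J}{\delta}\,\chi(x)\,(1+m\delta^2-x^2),
\qquad k(s)=\int\psi_0(x)\psi_0(x+s)\,dx.$$

Let $s\in[1,1+\delta]$. The integrand in $k(s)$ vanishes unless $|x|\le\delta$, and in that case $\chi(x+s)=1$. Therefore
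$$k(s)=\frac{2J}{\delta}\int\frac1\delta\rho\Big(\frac x\delta\Big)\big(1+m\delta^2-(x+s)^2\big)\,dx=\frac{2J}{\delta}(1-s^2).$$

On the support of $\chi$ we have $|1+m\delta^2-x^2|\le7\delta$. The second term of $\psi_0$ is thus bounded by $14J$ and supported on an interval of length $5\delta$. The two terms have disjoint supports, so
$$k(0)\le\frac J\delta+980J^2\delta<\frac{2J}{\delta}.$$

Let $\psi_1$ be the 4-periodization of $\psi_0$. The support of $\psi_0$ has diameter at most $1+4\delta$, so different periods do not meet under a shift by $s$. Hence
$$E\big(\psi_1(\theta+s)-\psi_1(\theta)\big)^2=\frac{k(0)-k(s)}2=\frac J\delta\,s^2-\frac12\Big(\frac{2J}\delta-k(0)\Big).$$
The constant term is strictly negative, so a suitable multiple $\psi$ of $\psi_1$ satisfies (3). This proves Lemma 2. $\blacksquare$

### B.2 Covariances along a path

Fix $g$ and write $\ell=\ell_g$. By induction on $g$, given $\omega$, the atoms of $\alpha_g$ are independent and uniformly distributed in their $g$-cells.

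For $x\in\mathbb R$, let $q(x)\in[0,1)$ be the relative position of $x$ in its $g$-cell, and let $U(x)$ be the relative position of the atom in that cell. Put
$$D(x)=\ell\big(\mathbf 1\{U(x)\le q(x)\}-q(x)\big).$$
Then $|D(x)|\le\ell$ and $E[D(x)\mid\omega]=0$.

Suppose that $x'=x+d\ell$ with $d\ge0$. If $q(x)<1-d$, the two points lie in the same cell, and the conditional covariance of $D(x)$ and $D(x')$ given $\omega$ is $\ell^2q(x)(1-q(x)-d)$. Otherwise it is zero. Since $q(x)$ is uniform,
$$E\,D(x)D(x')=\frac{\ell^2}{6}(1-d)_+^3.\tag{13}$$

Every $g$-cell has $\alpha_g$-mass equal to its length. Hence, almost surely,
$$2s\,\varepsilon_g(s)=D(s/2)-D(-s/2)+\sum_{h=1}^g\gamma_h\big(\psi(\theta_h+s/2)-\psi(\theta_h-s/2)\big).\tag{14}$$
As $\sum_{h\le g}\gamma_h\le2\ell$, this gives $|\varepsilon_g(s)|\le C\ell$.

The terms in (14) are centered and pairwise uncorrelated, by independence and by (13), since $s\ge1>\ell$. Using (3) and $\sum_{h\le g}\gamma_h^2=\ell^2$,
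$$4s^2\,E\varepsilon_g(s)^2=\frac{\ell^2}{3}+\ell^2\Big(\kappa s^2-\frac13\Big)=\kappa\ell^2s^2.$$
Thus $E\varepsilon_g(s)^2=v\ell_g^2$. Equation (7) follows because $\varepsilon_g(s)$ is a martingale in $g$.

For (8), retain only the contribution of the right endpoints to $\varepsilon_g(s)-\varepsilon_g(s')$, which is uncorrelated with the rest. With $d=|s-s'|/(2\ell)$, Equation (13) gives
$$E\big(\varepsilon_g(s)-\varepsilon_g(s')\big)^2
\ge\frac{\ell^2}{24}\Big(\frac1{s^2}+\frac1{s'^2}-\frac{2(1-d)_+^3}{ss'}\Big)
\ge\frac{\ell^2\min(d,1)}{12\,ss'}.$$
This proves Lemma 3. $\blacksquare$

## C Normal approximation of the weights

Since $\varphi(u)\ge1/(10L)$, it follows from (4) that
$$n^{-1/2}=o(p_g/L).\tag{15}$$
We also use that $\varphi$ and $\bar\Phi$ change by a factor $1+o(1)$ when $u$ is replaced by $u+o(1/u)$.

### C.1 Derivation of Equations (10) and (11)

We suppress the argument $s$. Under $P_s$, a function of the first $g$ levels in one coordinate is integrated against the density $f_g$. Expanding the logarithm and using Lemma 3, for $h\le g$,
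$$E_s\log f_g=\tfrac12v\ell_g^2+O(\ell_g^3),\qquad
\operatorname{Cov}_s(\log f_h,\log f_g)=v\ell_h^2+O(\ell_h\ell_g^2).$$
Now sum over the coordinates. By (5) and $n\ell_g^3\le1$, for $g\ne h$,
$$E_sX_g=-u\sigma_g+O(1),\qquad
\operatorname{Var}_sX_g=\sigma_g^2\,(1+O(\ell_g)),\qquad
\operatorname{Corr}_s(X_g,X_h)=O(1/b).$$

Let $T_g$ be $X_g$ standardized under $P_s$. By (4), any value of $X_g$ in $[0,\log n+1]$ corresponds to
$$T_g=u+O\Big(\frac{\log n}{\sigma_g}+u\ell_g\Big)=u+o(1/u).$$
So $I_g(s)$ is the event that $T_g$ lies in an interval of length $(1+o(1))/\sigma_g$ located at $u+o(1/u)$. Likewise, $\{X_h>0\}$ is the event that $T_h$ exceeds a threshold $u+o(1/u)$.

The pair $(T_g,T_h)$ is a sum of $n$ independent centered vectors of norm $O(n^{-1/2})$, and its covariance matrix tends to the identity. By (2), on convex sets its law differs by $O(n^{-1/2})$ from the normal law with the same covariance. This error is negligible by (15).

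Under the normal law, the interval has probability $(1+o(1))p_g$, which gives (10). Let $r=O(1/b)$ be the correlation. Given that the first component equals a point $t$ of the interval, the second exceeds its threshold with probability
$$\bar\Phi\Big(\frac{u+o(1/u)-rt}{\sqrt{1-r^2}}\Big)=\bar\Phi\big(u+o(1/u)\big)=\frac{1+o(1)}{10L},$$
because $u^2/b\to0$. This gives (11).

### C.2 Derivation of Equation (12)

Write $f=f_g(s)=1+\varepsilon$, $f'=f_g(s')=1+\varepsilon'$ and $\ell=\ell_g$. Since $f,f'\le2$,
$$H:=E\sqrt{ff'}=1-\tfrac12E\big(\sqrt f-\sqrt{f'}\big)^2\le1-\tfrac1{16}E(\varepsilon-\varepsilon')^2.\tag{16}$$
The same identity shows that $H=1+O(\ell^2)$. Define a probability measure by
$$d\tilde P=H^{-n}\sqrt{Z_g(s)Z_g(s')}\;dP.$$
On the event in (12) we have $Z_g(s)\le\sqrt e\,\sqrt{Z_g(s)Z_g(s')}$. Its $P_s$-probability is therefore at most
$$\sqrt e\;H^n\,\tilde P(I_g(s)).\tag{17}$$

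The coordinates are independent and identically distributed under $\tilde P$, and $\sqrt{ff'}=1+(\varepsilon+\varepsilon')/2+O(\ell^2)$. By (7) and the Cauchy–Schwarz inequality,
$$\tilde E\log f=\tfrac12E\varepsilon\varepsilon'+O(\ell^3)\le\tfrac12v\ell^2+O(\ell^3),\qquad
\widetilde{\operatorname{Var}}\,\log f=v\ell^2(1+O(\ell)).$$
Thus, under $\tilde P$, the variable $X_g(s)$ has mean at most $-u\sigma_g+O(1)$ and variance $\sigma_g^2(1+O(\ell))$. After standardization, $I_g(s)$ becomes an interval of length $(1+o(1))/\sigma_g$ lying to the right of $u-o(1/u)$.

By (2) and (15), $\tilde P(I_g(s))\le2p_g$. Inserting this in (17), and bounding $H^n$ by (16) and (8), gives (12). This completes the proof of Lemma 4. $\blacksquare$

## D Moments of the number of exceedances

### D.1 First moment

Fix $g\ge1$ and $s\in S_g$, and suppress the argument $s$. All nodes at level $g$ play the same role, so we may let $z$ lie on the fixed path of Section 3.4. By (9) and (10),
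$$N_g\,P(A(z,s))\le\frac1nP_s(I_g)\le\frac{2p_g}{n}.$$
Summing over $g$ and $s$ gives $EK^+\le2\Lambda/n$.

For the lower bound, put
$$\pi=P_s\big(X_h\le0\text{ for all }h>g\mid\mathcal F_z\big).$$
The $N_L/N_g$ leaves equal to or below $z$ contribute equally to the conditional mean of $Y_z$. Hence
$$E[Y_z\mid\mathcal F_z]=\frac1{N_g}E\big[Z_L\mathbf 1\{X_h\le0\text{ for all }h>g\}\mid\mathcal F_z\big]=\pi W_z.\tag{18}$$

We next show that
$$\operatorname{Var}(Y_z\mid\mathcal F_z)\le L\,W_z.\tag{19}$$
This is trivial if $z$ is a leaf. Otherwise, expand $Y_z^2$ and group the pairs of leaves $(w,w')$ by their last common ancestor $a$.

If $a=z$, the two summands are conditionally independent given $\mathcal F_z$. Such pairs contribute at most $E[Y_z\mid\mathcal F_z]^2$ in total.

If $a\ne z$, the product of the summands is at most $\mathbf 1\{W_a\le1\}W_wW_{w'}$. The two weights are conditionally independent given $\mathcal F_a$, also in the degenerate case $w=w'=a$. By (6), the pairs belonging to $a$ contribute at most
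$$E\big[\mathbf 1\{W_a\le1\}W_a^2\mid\mathcal F_z\big]\le E[W_a\mid\mathcal F_z].$$
By (6) again, the sum over the nodes $a$ at any one level is at most $W_z$. This proves (19).

Let $B=A(z,s)\cap\{\pi\ge1/2\}$, which belongs to $\mathcal F_z$. On $B$, Equations (18) and (19) show that $Y_z$ has conditional mean at least $n/2$ and conditional variance at most $eLn$. By Chebyshev's inequality,
$$P(Y_z<n/4\mid\mathcal F_z)\le\frac{16eL}{n}=o(1)\qquad\text{on }B.\tag{20}$$

Markov's inequality, applied to $1-\pi$, gives
$$P_s(I_g,\ \pi<1/2)\le2\sum_{h>g}P_s(I_g,\ X_h>0).$$
The condition on the ancestors always holds at the root. Therefore, by (10) and (11),
$$P_s(B)\ge P_s(I_g)-2\sum_{\substack{1\le h\le L\\h\ne g}}P_s(I_g,\ X_h>0)\ge\Big(\frac45-o(1)\Big)p_g.$$
Combining this with (9) and (20),
$$N_g\,P(G(z,s))\ge(1-o(1))\,\frac{P_s(B)}{en}\ge\frac{p_g}{4n}.$$
Summing over $g$ and $s$ proves Lemma 5. $\blacksquare$

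### D.2 Second moment

The quantity $E(K^+)^2$ is the sum of $P(A(z,s)\cap A(w,s'))$ over all ordered pairs. We treat the cases $w=z$ and $w\ne z$ separately.

*Pairs with $w=z$.* Let $z$ be at level $g$, and let $|s-s'|=j/(n\ell_g)$. If both events occur, then $I_g(s)$ holds and $Z_g(s')\ge Z_g(s)/e$. By (9) and (12),
$$N_g\,P\big(A(z,s)\cap A(z,s')\big)\le\frac{Cp_g}{n}\exp\big(-c\min(j,n\ell_g^2)\big).$$
Since $n\ell_g^2\ge n^{1/10}$ and $|S_g|\le n^{3/5}$, the sum of the exponential factors over $s'\in S_g$ is bounded. These pairs contribute at most $C\Lambda/n$.

*Pairs with $w\ne z$.* At the cost of a factor two, assume that the level of $w$ is at least that of $z$. The last common ancestor $a$ of $z$ and $w$, which may be $z$ itself, is then a proper ancestor of $w$. Consequently $A(w,s')$ requires both $W_a(s')\le1$ and $W_w(s')\ge n$.

The randomness used strictly below $a$ on the path to $w$ is independent of $\mathcal F_z$. Markov's inequality therefore gives
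$$P\big(A(w,s')\mid\mathcal F_z\big)\le\frac1n\,\mathbf 1\{W_a(s')\le1\}\,E[W_w(s')\mid\mathcal F_a].$$
Fix $a$, the level of $w$, and $s'$. By (6), the sum of the right hand side over $w$ is at most $1/n$. There are at most $L+1$ choices of $a$, at most $L$ levels, and at most $n^{3/5}$ choices of $s'$. Hence
$$\sum_{(w,s')}P\big(A(w,s')\mid\mathcal F_z\big)\le L(L+1)\,n^{-2/5}\le1.$$
As $A(z,s)\in\mathcal F_z$, the pairs with $w\ne z$ contribute at most $2EK^+\le4\Lambda/n$. Adding the two cases proves Lemma 6. $\blacksquare$
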